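\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\pth}{\mathrm{path}}
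\newcommand{\orb}[1]{\langle #1\rangle}

\title{Testing Every Label-Invariant Property with High Probability:\\
The Sample Complexity up to a Factor $1+o(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give one formula for the sample complexity of testing an arbitrary label-invariant property of discrete distributions with small error probability $\delta$. It applies to one distribution or to any fixed number of them, and it includes the leading constant. For every $\gamma$ and every $\delta$ with $\log(1/\delta)\ge\mathrm{poly}(1/\gamma)$, the formula is correct up to a factor $1\pm\gamma$, a change of $\gamma$ in the distance parameter, and $\mathrm{poly}(1/\gamma)\log(1/\delta)$ additional samples. None of these losses depends on the domain size or on the property.

A single algorithm attains the bound for every property, without knowing the distance parameter. The matching lower bound always comes from one pair of distributions, randomly relabeled. The results extend to tolerant testing, to unequal error probabilities, and to estimation. They are a large-domain counterpart of Hoeffding's theorem on universal hypothesis testing.
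\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

In distribution testing~\cite{BFRSW13}, one sees samples from an unknown distribution on a large domain. The task is to decide whether it has a property $\cP$ or is $\eps$-far from $\cP$ in total variation distance. Diakonikolas, Gouleakis, Kane, Peebles and Price~\cite{DGKPP21} asked for the sample complexity of a given property in terms of all the parameters, the error probability $\delta$ among them. They found it, up to constant factors, for closeness, independence and two related problems. As elsewhere in the field, the statistics and the hard instances were designed for the properties at hand.

On a \emph{fixed} domain there is a general answer as $\delta\to0$. Hoeffding~\cite{Hoe65} showed that one test has the best error exponent for every hypothesis, and that the exponent is the value of an optimization problem over KL divergences. His proof takes a union bound over empirical distributions. It therefore needs $\log(1/\delta)$ to be at least of the order of the domain size, and says nothing about sublinear testers.

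\begin{question}\label{q:main}
Is there one formula for the sample complexity, and one algorithm attaining it, that apply to general properties on arbitrarily large domains?
\end{question}

\subsection{Our Contributions}

We answer Question~\ref{q:main} for all label-invariant properties.

Fix an integer $r\ge1$. We consider distributions $p$ on $[n]\times[r]$, with rows $p_i\in\R_+^r$. A set of distributions is \emph{label-invariant} if it is closed under permuting the rows. For $r=1$ this covers uniformity, support size, entropy, and every other symmetric property. For larger $r$ it covers closeness and other properties of $r$ distributions, where each sample comes from a random one of them, as in the collections model of~\cite{DGKPP21}. It also covers conditional independence of two bounded variables given a variable with $n$ values.

We write $\orb p$ for the set of relabelings of $p$. We write $\cQ^\gamma$ for the set of distributions on $[n]\times[r]$ within total variation distance $\gamma$ of a member of $\cQ$.

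\begin{definition}[Sample complexity]
$S(\cP,\cQ;\alpha,\beta)$ is the least number of samples with which some algorithm accepts every $p\in\cP$ with probability at least $1-\alpha$ and rejects every $q\in\cQ$ with probability at least $1-\beta$.
\end{definition}

The \emph{fingerprint} of a sample is the vector $F=(F_y)_{y\in\N^r}$, where $F_y$ is the number of rows whose vector of counts equals $y$. Here $0\in\N$. For $v\in\R_+^r$, let $\pi_v$ be the law of $r$ independent Poisson variables with means $v_1,\dots,v_r$.

\begin{definition}[The formula]\label{def:K}
For a nonnegative vector $F$ and $k>0$, let
\[
I(F\mid kp)=\inf\Big\{\sum_{i=1}^n D(R_i\,\|\,\pi_{kp_i})\;:\;R_1,\dots,R_n\text{ are distributions on }\N^r,\ \sum_{i=1}^nR_i=F\Big\},
\]
where $D$ is the KL divergence. Let $K(\cP,\cQ;\alpha,\beta)$ be the supremum of those $k$ for which there are $p\in\cP$, $q\in\cQ$ and $F$ with
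\[
I(F\mid kp)\le\log(1/\alpha)\qquad\text{and}\qquad I(F\mid kq)\le\log(1/\beta).
\]
\end{definition}

For a given pair $(p,q)$ and a given $k$, this is a convex feasibility problem that involves only the laws of single rows. We write $S(\cP,\eps,\delta)$ and $K(\cP,\eps,\delta)$ when $\alpha=\beta=\delta$ and $\cQ$ consists of the distributions $\eps$-far from $\cP$. Throughout, $C$ and $c$ denote positive constants that depend only on $r$.

\begin{theorem}[Characterization]\label{thm:main}
For every $n$, every label-invariant $\cP$, all $0<\gamma<\min(\eps,1/2)$, and all $\delta$ with $\log(1/\delta)\ge\gamma^{-C}$,
\[
(1-\gamma)\,K(\cP,\eps+\gamma,\delta)-\frac{\log(1/\delta)}{\gamma^{C}}
\;\le\;S(\cP,\eps,\delta)\;\le\;
(1+\gamma)\,K(\cP,\eps-\gamma,\delta)+\frac{\log(1/\delta)}{\gamma^{C}} .
\]
\end{theorem}

Suppose that $\delta\to0$, however slowly compared with $n$, and that the sample complexity is $\omega(\log(1/\delta))$. Then we can let $\gamma\to0$, and the theorem gives the sample complexity up to a factor $1+o(1)$ and an $o(1)$ change in $\eps$. For $\exp(-\gamma^{-C})<\delta\le1/3$, standard amplification shows that the formula at $\delta=\exp(-\gamma^{-C})$ loses only a further factor $\mathrm{poly}(1/\gamma)$.

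Theorem~\ref{thm:main} is a special case of a statement about two arbitrary sets, which includes tolerant testing. Call $(\alpha,\beta)$ \emph{$\gamma$-admissible} if $\log(1/\alpha)\ge\gamma^{-C}$ and $\gamma\le\log\beta/\log\alpha\le1/\gamma$. We omit $\alpha,\beta$ from the notation and put
\[
T=\gamma^{-C}\log(1/\alpha),\qquad S_2(\cP,\cQ)=\sup_{p\in\cP,\,q\in\cQ}S(\orb p,\orb q).
\]
Thus $S_2$ is the sample complexity of a tester that is told both candidate distributions up to relabeling. For label-invariant sets, $S_2\le S$.

\begin{theorem}[General Hypotheses]\label{thm:general}
For all label-invariant $\cP,\cQ$, all $\gamma\in(0,1/2)$ and all $\gamma$-admissible $(\alpha,\beta)$,
\[
S(\cP,\cQ)\le(1+\gamma)K(\cP,\cQ^\gamma)+T
\qquad\text{and}\qquad
K(\cP,\cQ)\le(1+\gamma)S_2(\cP,\cQ^\gamma)+T .
\]
\end{theorem}

So every label-invariant testing problem is about as hard as its hardest pair. No convexity is assumed, and $\cP$ is never enlarged. The latter is essential, since tolerant testing can be much harder than ordinary testing.

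Our algorithm does not depend on the alternative, and it is optimal against each alternative separately.

\begin{theorem}[Universal Tester]\label{thm:universal}
There is an algorithm that is given a label-invariant $\cP$, parameters $\alpha,\gamma$, and $m\ge T$ samples, and has the following guarantee for every $\gamma$-admissible $(\alpha,\beta)$. It accepts each $p\in\cP$ with probability at least $1-\alpha$. It rejects, with probability at least $1-\beta$, each $q$ for which
\[
m\ge(1+\gamma)\min\big\{K(\cP,\orb q^\gamma),\,S_2(\cP,\orb q^\gamma)\big\}+T .
\]
\end{theorem}

The algorithm builds a confidence set, which also gives optimal estimators.

\begin{corollary}[Estimation]\label{cor:est}
Let $\log(1/\delta)\ge\gamma^{-C}$. From $(1+\gamma)m_0+\gamma^{-C}\log(1/\delta)$ samples one can form a set of distributions for which the following holds with probability at least $1-\delta$, simultaneously for all $f$ and $\eps$. If $f$ is label-invariant, $1$-Lipschitz in total variation distance, and can be estimated within $\eps$ with confidence $1-\delta$ from $m_0$ samples, then the midpoint of the range of $f$ on the set has error at most $\eps+\gamma$.
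\end{corollary}

To illustrate the formula, we evaluate it for generalized uniformity, a non-convex property whose sample complexity for constant $\delta$ was found up to constant factors in~\cite{BC17,DKS18}.

\begin{corollary}[Generalized Uniformity]\label{cor:gu}
Let $\cP$ consist of the distributions that are uniform on some subset of $[n]$. Fix $\xi>0$ and then any sufficiently small $\eps>0$. If $\delta\to0$ and $\log(1/\delta)/n\to0$, then eventually
\[
S(\cP,\eps,\delta)=(1\pm\xi)\big(3n^2\log(1/\delta)/\eps^4\big)^{1/3}.
\]
\end{corollary}

Our results concern samples only. The algorithm searches over $\cP$, and we claim no bound on its running time. Since $r$ is fixed, independence of two large variables is not covered.

\subsection{Overview of Techniques}

\paragraph{Tester.}
We accept if some $p\in\cP$ can produce, at a cost $I$ of about $\log(1/\alpha)$, a fingerprint close to the observed one. The main measure of closeness discounts the entry $F_y$ exponentially in the size of $y$. In this metric the likely fingerprints have a cover whose size does not depend on $n$, so Hoeffding's union bound becomes affordable. The difficulty is to show that the discount discards nothing that another tester could use.

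\paragraph{Sample Complexity Lower Bound.}
Suppose that $p$ and $q$ can both be tilted cheaply so as to have nearly the same mean fingerprint. We form a hybrid $q'$ by replacing rows of $p$ with rows of $q$, with a probability that decays exponentially in the mass of the row. The heavy rows of $p$ and $q$ are nearly the same, so $q'$ is close to a relabeling of $q$.

We then have to show that the tilted fingerprint \emph{laws} of $p$ and $q'$ overlap. Equal means do not suffice, because the number of relevant entries grows with $n$. Nor can the entries be treated as independent, because the number of rows in an isolated range of masses is almost deterministic.

We instead write the difference of the two fingerprints as the boundary of a flow on the lattice $\N^r$. Random cancellation makes the flow through a point about the square root of the number of rows there. We then discard a small fraction of the samples, twice. The first round shrinks the flow, relative to this square root, by a factor that is summable over the lattice. The randomness of the second round hides what remains. Only a small fraction of the samples is spent, which preserves the leading constant.

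\subsection{Prior Work}

The dependence on $\delta$ was determined up to constants for identity in~\cite{DGPP18}, and for closeness and independence in~\cite{DGKPP21}. Kim~\cite{Kim26} studies unequal error probabilities. Leading constants for uniformity were studied by Huang and Meyn~\cite{HM13} and by Gupta and Price~\cite{GP22}. These results concern individual properties.

The closest general result is the canonical tester of P.~Valiant~\cite{Val11}. It is optimal up to a factor $n^{o(1)}$, at constant confidence, for gap problems about continuous symmetric functionals, with slack in both hypotheses. It does not apply to ordinary closeness testing. Valiant and Valiant~\cite{VV11} and Polyanskiy and Wu~\cite{PW19} use duality to obtain near-optimal estimators of \emph{additive} functionals. The idea of searching for a distribution whose expected fingerprint fits the data comes from~\cite{VV17}.

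Profile maximum likelihood competes with every symmetric estimator~\cite{ADOS17,HS21}. With $k$ samples, the bound of Han and Shiragur turns an error probability $\delta$ into $\delta^{1-c}\exp(O(k^{1/3+c}))$. It is thus informative when $\log(1/\delta)$ is polynomial in $k$, whereas our condition on $\delta$ involves neither $k$ nor $n$. Our function $I$ is closely related to the Sinkhorn approximation of the profile likelihood~\cite{ACSS21}. Soft cutoffs between light and heavy elements also appear in~\cite{HS21}.

Without slack, competing with a tester that knows the distributions up to relabeling can cost a polynomial factor~\cite{ADJOPS12}. Blanc, Canonne and Waingarten~\cite{BCW25} obtain a polylogarithmic factor for uniformity and ask about other symmetric properties. Theorem~\ref{thm:universal} gives the factor $1+\gamma$ for all of them, against the weaker benchmark in which $q$ may be perturbed by $\gamma$. Han and Niles-Weed~\cite{HN24} compare randomly permuted product measures with i.i.d.\ mixtures. Their bounds deteriorate with the largest Poisson mean, which is unbounded here. Our flows adapt the canonical paths used for Markov chains~\cite{DS91}.

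\subsection{Organization}

Section~\ref{sec:prelims} collects notation and standard facts. Section~\ref{sec:tester} gives the tester, and Section~\ref{sec:lb} the lower bound. Section~\ref{sec:proofs} deduces the main theorems. Appendix~\ref{app:gu} proves Corollary~\ref{cor:gu}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}

We write $|v|$ for the $\ell_1$ norm on $\R^r$, and Lipschitz constants refer to this norm. An \emph{array} is a tuple $\lambda=(\lambda_1,\dots,\lambda_n)$ of points of $\R_+^r$, and its mass is $\|\lambda\|=\sum_i|\lambda_i|$. A sample from $\lambda$ consists of independent counts $N_i\sim\pi_{\lambda_i}$. This is the same as $\Poi(\|\lambda\|)$ draws from the distribution $\lambda/\|\lambda\|$. The expected fingerprint is $\Phi(\lambda)=\sum_i\pi_{\lambda_i}$.

A \emph{tilt} of $\lambda$ is a tuple $(R_i)$ of distributions on $\N^r$. Its \emph{cost} is $\sum_iD(R_i\|\pi_{\lambda_i})$ and its \emph{mean} is $\sum_iR_i$. Let $h(u)=u\log u-u+1$, so that $D(R\|\pi)=\sum_y\pi(y)h(R(y)/\pi(y))$. For $M\ge1$, elementary calculus gives
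\begin{equation}\label{eq:h}
h(u)\ge(\sqrt u-1)^2,\qquad u\log^2u\le2h(u)\ \text{ for }u\le1,\qquad u\log^2u\le CMh(u)\ \text{ for }u\le e^M .
\end{equation}

In Sections~\ref{sec:tester}--\ref{sec:proofs}, $\gamma$ is below a small constant, and
\begin{equation}\label{eq:params}
\eta=\gamma^4,\qquad\theta=1-\eta,\qquad L\ge\gamma^{-C_0},\qquad k\ge\gamma^{-C_0}L ,
\end{equation}
where $C_0$ is sufficiently large. We write $X\lesssim Y$ if $X\le\gamma^{-C}Y$ for a constant $C$ that does not depend on $C_0$. We use two metrics on fingerprints:
\[
H(F,F')^2=\sum_y\theta^{|y|/2}\Big(\sqrt{F_y}-\sqrt{F'_y}\Big)^2,\qquad
W(F,F')=\sup_\varphi\sum_y\varphi(y)(F_y-F'_y).
\]
The supremum is over $1$-Lipschitz $\varphi$ with $\varphi(0)=0$.

To \emph{thin} a sample is to keep each draw independently with probability $\theta$. A count $z$ then becomes $x$ with probability
\[
\Bin_\theta(z,x)=\binom zx\theta^{|x|}(1-\theta)^{|z-x|},\qquad\text{where }\binom zx=\prod_s\binom{z_s}{x_s}.
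\]
Thinning turns a sample from $\lambda$ into a sample from $\theta\lambda$. It acts on an integer fingerprint, viewed as a multiset of $n$ points of $\N^r$, by moving the points independently.

\subsection{Basic Facts}

\begin{fact}[Chernoff bound]\label{f:chernoff}
If $X$ is a sum of independent indicators and $t\ge0$, then each of the events $\sqrt X\ge\sqrt{\E X}+t$ and $\sqrt X\le\sqrt{\E X}-t$ has probability at most $e^{-t^2}$.
\end{fact}

\begin{fact}[see \cite{BL98}]\label{f:lip}
Let $Z$ be a function of a sample from an array of mass $k$ that changes by at most $1$ when a draw is added. Then $\E e^{t(Z-\E Z)}\le e^{Ckt^2}$ for $|t|\le1$.
\end{fact}

\begin{fact}\label{f:marg}
If a law $R$ has marginals $R_i$, then $\sum_iD(R_i\|P_i)\le D(R\|\bigotimes_iP_i)$.
\end{fact}

\begin{fact}\label{f:aff}
The affinity $\aff(P,Q)=\sum_x\sqrt{P(x)Q(x)}$ is multiplicative over products and does not decrease when the same random map is applied to both laws. It is at least $(1+\chi^2(P\|Q))^{-1/2}$. The two error probabilities of any test between $P$ and $Q$ sum to at least $\aff(P,Q)^2/2$.
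\end{fact}

\begin{lemma}\label{lem:tilt}
Let $\|\lambda\|=k$ and $a=\Phi(\lambda)$. If a tilt of $\lambda$ has mean $F$ and cost at most $\ell\le k$, then
\[
\sum_y\big(\sqrt{F_y}-\sqrt{a_y}\big)^2\le\sum_ya_yh(F_y/a_y)\le\ell\qquad\text{and}\qquad W(F,a)\le C\sqrt{k\ell}.
\]
\end{lemma}
\begin{proof}
The first part follows from \eqref{eq:h} and the convexity of $h$. For the second, apply Fact~\ref{f:lip} to $Z=\sum_i\varphi(N_i)$. The variational formula for KL divergence gives $t\sum_y\varphi(y)(F_y-a_y)\le\ell+Ckt^2$. Take $t=\sqrt{\ell/k}$.
\end{proof}

\section{Sample-Optimal Universal Tester}\label{sec:tester}

\begin{definition}
A distribution $p$ \emph{explains $F$ at level $A$} if $W(F,\Phi(kp))\le\eta k$ and $kp$ has a tilt of cost at most $A+\eta L$ whose mean $F'$ satisfies $H(F,F')\le\eta\sqrt L$.
\end{definition}

\begin{algorithm}[H]
\SetKwInOut{Input}{Input}
\Input{a property $\cP$, parameters $\alpha,\gamma$, and a budget of $m$ samples.}
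Set $A=\log(1/\alpha)$, $L=A/\gamma$ and $k=m/(1+\gamma)$.\\
Draw $m'\sim\Poi(k)$. If $m'>m$, return ``NO''.\\
Draw $m'$ samples and compute their fingerprint $F$.\\
Return ``YES'' if some $p\in\cP$ explains $F$ at level $A$, and ``NO'' otherwise.
\caption{\textsc{UniversalTest}}
\end{algorithm}

\medskip
The next lemma bounds both types of error.

\begin{lemma}\label{lem:explain}
Let $0\le A\le L$, and let $F$ be the fingerprint of a sample from $kp$. With probability at least $1-e^{-A}$, the sample has at most $(1+\gamma)k$ draws and $p$ explains $F$ at level $A$.
\end{lemma}

\begin{proof}
Write $\lambda=kp$ and $a=\Phi(\lambda)$.

\emph{The metric $W$.} Put $U=k^{1/(r+3)}$. A row with $|\lambda_i|>U$ contributes at most $C\sqrt{|\lambda_i|}\le C|\lambda_i|/\sqrt U$ to $\E W(F,a)$. Let $a^\circ$ be the expected fingerprint of the other rows. They contribute at most
\[
\sum_{y\ne0}|y|\sqrt{a^\circ_y}\le\Big(\sum_{y\ne0}|y|^{-r-1}\Big)^{1/2}\Big(\sum_y|y|^{r+3}a^\circ_y\Big)^{1/2}\le C\sqrt{kU^{r+2}} .
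\]
So $\E W(F,a)\le Ck^{1-1/(2r+6)}\le\eta k/2$. By Fact~\ref{f:lip}, the conditions on $W$ and on the number of draws fail with probability at most $2e^{-c\eta^2k}\le e^{-2L}$.

\emph{The tilt.} By Fact~\ref{f:chernoff}, except with probability $Ce^{-2L}$, the fingerprint lies in the box
\[
\big|\sqrt{F_y}-\sqrt{a_y}\big|\le\sqrt{2L+|y|}\quad\text{for all }y .
\]
Let $y_0=(4/\eta)\log L$. Partition the box into smaller boxes by cutting the range of $\sqrt{F_y}$ into intervals of length at most $1$, for each $y$ with $|y|\le y_0$. This gives at most $(CL)^{(y_0+1)^r}\le e^{\eta L/2}$ cells. Since $\theta^{y_0/4}\le1/L$, the squared $H$-diameter of a cell is at most
\[
\sum_{|y|\le y_0}\theta^{|y|/2}+4\sum_{|y|>y_0}\theta^{|y|/2}(2L+|y|)\lesssim1 ,
\]
and hence at most $\eta^2L$.

The cells of probability less than $e^{-A-\eta L}$ have total probability at most $e^{-A-\eta L/2}$. For any other cell, let $R_i$ be the law of $N_i$ given that $F$ lies in the cell. (This use of conditional marginals is due to Csisz\'ar~\cite{Csi84}.) By Fact~\ref{f:marg}, the tilt $(R_i)$ costs at most $A+\eta L$. Its mean is the conditional expectation of $F$, which lies in the same cell. Adding the three failure probabilities proves the lemma.
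\end{proof}

\section{Sample Complexity Lower Bound}\label{sec:lb}

We show that whenever our tester can confuse two distributions, every tester confuses a nearby pair.

\begin{proposition}\label{prop:lb}
Let $A,B\in[\gamma^2L,L]$. Suppose that $p$ explains $F$ at level $A$ and $q$ explains $F$ at level $B$, for some nonnegative vector $F$. Then there is $q'\in\orb q^{C\gamma}$ such that
\[
S(\orb p,\orb{q'};e^{-A},e^{-B})\ge(1-C\gamma)k\qquad\text{and}\qquad K(\orb p,\orb{q'};e^{-A},e^{-B})\ge(1-C\gamma)k .
\]
\end{proposition}

\subsection{Roadmap of this Section}

Section~\ref{ss:thin} gives a criterion for two fingerprints to look alike after thinning. Section~\ref{ss:agree} adjusts the two tilts so that their means agree. Section~\ref{ss:inst} builds a random hybrid with two coupled samples, and Section~\ref{ss:suit} shows that the hybrid is close to $q$. Section~\ref{ss:flow} bounds the flow between the two samples, and Section~\ref{ss:finish} completes the proof.

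Throughout, $\lambda=kp$, $\mu=kq$, $a=\Phi(\lambda)$ and $b=\Phi(\mu)$. The hypothesis and Lemma~\ref{lem:tilt} give
\begin{equation}\label{eq:ab}
W(a,b)\le2\eta k,\qquad b_y\le C\big(a_y+L\theta^{-|y|/2}\big).
\end{equation}

\subsection{Thinning Hides Small Flows}\label{ss:thin}

Join two points of $\N^r$ by an edge if they are at distance $1$. A \emph{flow} $g$ is a finitely supported integer function on the edges. Its boundary is $\partial g=\sum_eg_e(\mathbf 1_{e^+}-\mathbf 1_{e^-})$, where $e^+$ and $e^-$ are the upper and lower endpoints of $e$. Its \emph{load} at $x$ is $\ell_x=\sum_{e\ni x}|g_e|$.

\begin{lemma}\label{lem:thin}
Let $G,G'$ be integer fingerprints with $G-G'=\partial g$. Let $\cX$ be a set of points at which $G_x\ge\max(1,2\ell_x)$. The laws of the thinnings of $G$ and $G'$ have affinity at least
\[
\exp\Big(-\frac1\eta\sum_{x\in\cX}\frac{\ell_x^2}{G_x}-\frac1\eta\sum_{x\notin\cX}(1+|x|)\ell_x\Big).
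\]
\end{lemma}

\begin{proof}
Let $g^\circ$ be the restriction of $g$ to edges with both endpoints in $\cX$. Regard $\partial g^\circ$ as a sum of \emph{units} $\mathbf 1_x-\mathbf 1_{x'}$, with $|g^\circ_e|$ units on the edge $e$. Let $J^+$ and $J^-$ be the multisets of the points $x$ and $x'$ of these units. Let $E^+$ and $E^-$ be the positive and negative parts of $\partial(g-g^\circ)$, and put
\[
Y=G-J^+-E^+=G'-J^--E^- .
\]
For $x\in\cX$ we have $Y_x\ge G_x-\ell_x\ge G_x/2$. For $x\notin\cX$ we have $Y_x=\min(G_x,G'_x)$. So $Y$ is a multiset of points common to $G$ and $G'$. We split both fingerprints into blocks and multiply the affinities of the blocks. After thinning we may ignore points at the origin, since their number is determined by the rest.

Take a unit on an edge with endpoints $x-e_s$ and $x$. Give it $j=\lfloor Y_x/\ell_x\rfloor$ of the common points at $x$, using different points for different units. On one side this block has $j+1$ points at $x$. On the other it has $j$ points at $x$ and one at $x-e_s$. In each point at $x$, mark one draw of type $s$. The number of marked draws that survive is binomial with success probability $\theta$, with $j+1$ trials on one side and $j$ on the other. Given this number, the two thinned blocks have the same law. The $\chi^2$ divergence of the second binomial from the first is $\theta/(\eta(j+1))$. So the block has affinity at least
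\[
\exp\big(-1/(2\eta(j+1))\big)\ge\exp\big(-\ell_x/(\eta G_x)\big).
\]
At most $\ell_x$ units have upper endpoint $x$, which gives the first sum.

A point $x$ of $E^+$ or $E^-$ forms a block that is empty on the other side. It is erased with probability $\eta^{|x|}$, so the block has affinity $\eta^{|x|/2}$. The norms of all these points sum to at most $\sum_{x\notin\cX}(2|x|+1)\ell_x$, which gives the second sum. The unused common points have affinity $1$.
\end{proof}

\subsection{Making the Tilts Agree}\label{ss:agree}

Put $M=1+\eta^{-2}$.

\begin{claim}\label{cl:agree}
There are functions $u_i,u'_j:\N^r\to[0,e^M]$ such that each $\pi_{\lambda_i}u_i$ and each $\pi_{\mu_j}u'_j$ has total mass at most $1$, $\sum_i\pi_{\lambda_i}u_i=\sum_j\pi_{\mu_j}u'_j$, and
\begin{equation}\label{eq:cost}
\sum_{i,y}\theta^{|y|/2}\pi_{\lambda_i}(y)h(u_i(y))\le A+C\eta L,\qquad
\sum_{j,y}\theta^{|y|/2}\pi_{\mu_j}(y)h(u'_j(y))\le B+C\eta L .
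\end{equation}
\end{claim}

\begin{proof}
Start with the densities of the two tilts. Their means are at $H$-distance at most $2\eta\sqrt L$. Replace each value above $e^M$ by $0$. This lowers $h$. Since $h(u)\ge u(\log u-1)$, it removes a total mass of at most $2\eta^2L$ on each side. The new means $F^1,F^2$ therefore satisfy $H(F^1,F^2)\le5\eta\sqrt L$.

For each $y$, multiply the densities on the side with the larger mean by the factor $t_y\in[0,1]$ that makes the means equal. For $t\in[0,1]$,
\[
h(tu)=h(u)+uh(t)-(1-t)u\log u\le(1+\eta)h(u)+2u(1-t)^2/\eta .
\]
Here we used $h(t)\le(1-t)^2$ and, for $u<1$, the AM--GM inequality with \eqref{eq:h}. Also,
\[
\max(F^1_y,F^2_y)(1-t_y)^2\le4\Big(\sqrt{F^1_y}-\sqrt{F^2_y}\Big)^2 .
\]
So each sum in \eqref{eq:cost} grows by at most $2\eta L+8H(F^1,F^2)^2/\eta\le C\eta L$.
\end{proof}

\subsection{Lower Bound Instance}\label{ss:inst}

Let $w(v)=e^{-\eta|v|}$, and note that $\theta^{|y|}\pi_v(y)=w(v)\pi_{\theta v}(y)$. Define
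\[
\rho_i(y)=(1-\gamma)\theta^{|y|}\pi_{\lambda_i}(y)u_i(y),\qquad
m_i=\sum_y\rho_i(y)=(1-\gamma)w(\lambda_i)\bar u_i ,
\]
where $\bar u_i$ is the mean of $u_i$ under $\pi_{\theta\lambda_i}$. Define $\rho'_j,m'_j,\bar u'_j$ in the same way from $\mu_j$ and $u'_j$. Then $m_i,m'_j\le1$ and $\sum_i\rho_i=\sum_j\rho'_j$.

Independently for each $i\in[n]$, do the following.
\begin{enumerate}
\item With probability $1-m_i$, set $\zeta_i=\lambda_i$ and draw $X_i=X'_i\sim\pi_{\theta\lambda_i}$.
\item Otherwise, call row $i$ \emph{replaced}. Draw $Y_i\sim\rho_i/m_i$. Draw an index $j(i)=j$ with probability proportional to $\rho'_j(Y_i)$, and set $\zeta_i=\mu_{j(i)}$. Then, with fresh randomness, draw $X_i\sim\rho_i/m_i$ and $X'_i\sim\rho'_{j(i)}/m'_{j(i)}$.
\end{enumerate}
Because $\sum_i\rho_i=\sum_j\rho'_j$, we have
\begin{equation}\label{eq:balance}
\sum_i\pr[j(i)=j,\ Y_i=y]=\rho'_j(y)=\sum_i\pr[j(i)=j,\ X'_i=y].
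\end{equation}

Let $\cG$ record the replaced rows and their indices $j(i)$. It determines the array $\zeta$. Given $\cG$, the vector $X$ has density $e^\Lambda$ with respect to a sample from $\theta\lambda$, and $X'$ has density $e^{\Lambda'}$ with respect to a sample from $\theta\zeta$, where
\[
\Lambda=\sum_{i\text{ replaced}}\log\frac{u_i(X_i)}{\bar u_i},\qquad
\Lambda'=\sum_{i\text{ replaced}}\log\frac{u'_{j(i)}(X'_i)}{\bar u'_{j(i)}} .
\]

\begin{claim}\label{cl:ratio}
With probability at least $0.99$, we have $\Lambda\le A'$ and $\Lambda'\le B'$, where $A'=(1-\gamma)A+C\eta L$ and $B'=(1-\gamma)B+C\eta L$.
\end{claim}

\begin{proof}
Let $\E_i$ denote expectation under $\pi_{\theta\lambda_i}$. By \eqref{eq:cost},
\[
\E\Lambda=(1-\gamma)\sum_iw(\lambda_i)\big(\E_ih(u_i)-h(\bar u_i)\big)\le(1-\gamma)A+C\eta L .
\]
The rows are independent. By \eqref{eq:h} and $h(\bar u_i)\le\E_ih(u_i)$,
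\[
\var\Lambda\le2\sum_iw(\lambda_i)\big(\E_i[u_i\log^2u_i]+\bar u_i\log^2\bar u_i\big)\le CML .
\]
Chebyshev's inequality bounds the probability of a deviation of $\eta L$. By \eqref{eq:balance}, the same computation applies to $\Lambda'$.
\end{proof}

\subsection{Suitability}\label{ss:suit}

\begin{claim}\label{cl:close}
With probability at least $0.99$, some permutation $\sigma$ satisfies $\sum_i|\zeta_i-\mu_{\sigma(i)}|\le C\gamma k$.
\end{claim}

\begin{proof}
By Kantorovich duality, the minimum over $\sigma$ is the supremum of $\sum_i\varphi(\zeta_i)-\sum_j\varphi(\mu_j)$ over $1$-Lipschitz $\varphi:\R_+^r\to\R$ with $\varphi(0)=0$. By Markov's inequality, it suffices to bound the expectation of this supremum by $C\gamma k$. Call a row \emph{large} if its norm exceeds $U=2M/\eta$. A large row $v$ has $e^Mw(v)\le\eta$.

\emph{The mean.} For fixed $\varphi$, by \eqref{eq:balance}, the mean is
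\[
\sum_i(1-m_i)\varphi(\lambda_i)-\sum_j(1-m'_j)\varphi(\mu_j).
\]
By \eqref{eq:h} we have $|\bar u_i-1|\le\eta+2h(\bar u_i)/\eta$. Treating the large rows separately and using \eqref{eq:cost}, we get
\[
\sum_i|m_i-w(\lambda_i)|\,|\lambda_i|\le\gamma k+2\eta k+CUL/\eta\le C\gamma k ,
\]
and similarly for $\mu$. So, up to $C\gamma k$, the mean equals $\sum_i\psi(\lambda_i)-\sum_j\psi(\mu_j)$, where $\psi=(1-w)\varphi$. This function satisfies
\[
|\psi(v)-\psi(v')|\le2\min\{1,\eta(|v|+|v'|)\}\,|v-v'| .
\]
For $N\sim\pi_v$ we have $\E|N-v|^2\le r|v|$, and therefore
\[
|\E\psi(N)-\psi(v)|\le C\min\big\{|v|^{1/2},\ \eta|v|^{3/2}+\eta|v|\big\}\le C\sqrt\eta\,|v| .
\]
Hence $\sum_i\psi(\lambda_i)-\sum_j\psi(\mu_j)\le C\sqrt\eta\,k+2W(a,b)\le C\gamma k$.

\emph{The fluctuation.} The large rows that are removed or inserted have expected total norm at most $2\eta k$. For the other rows, cut each shell $\{2^t\le|v|<2^{t+1}\}$, with $t\in\mathbb Z$ and $2^t\le U$, into at most $C\eta^{-r}$ cells of diameter at most $\eta2^t$. Moving each row to a fixed point of its cell costs $C\eta k$ in expectation, uniformly in $\varphi$. The number of $\zeta_i$ in a cell is a sum of independent indicators, so its variance is at most the number of rows of $\lambda$ and $\mu$ in that cell. A shell contains at most $2k2^{-t}$ such rows. By Cauchy--Schwarz, the expected supremum of the remaining fluctuation is at most
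\[
\sum_{2^t\le U}2^{t+1}\sqrt{C\eta^{-r}k2^{-t}}\lesssim\sqrt k .
\]
By \eqref{eq:params}, this sum is at most $\gamma k$.
\end{proof}

\subsection{Bounding the Flow}\label{ss:flow}

Let $\nu=\Phi(\theta^2\lambda)$.

\begin{claim}\label{cl:flow}
One can couple thinnings of $X$ and $X'$ so that their fingerprints satisfy $G-G'=\partial g$ for a flow $g$ whose loads obey
\begin{equation}\label{eq:load}
\E\sum_x\frac{(1+|x|)^2\,\ell_x}{\sqrt{\nu_x+L}}\lesssim1 .
\end{equation}
\end{claim}

\begin{proof}
\emph{Step 1: a flow between $X$ and $X'$.} For a row $v$, let $o=\lfloor\theta v\rfloor$ be the mode of $\pi_{\theta v}$. Let $\pth_v(y)$ be the unit flow along the shortest path from $o$ to $y$ that corrects the coordinates in the order $1,\dots,r$. Put
\[
f=\sum_{i\text{ replaced}}\Big(\pth_{\lambda_i}(X_i)-\pth_{\lambda_i}(Y_i)+\pth_{\zeta_i}(Y_i)-\pth_{\zeta_i}(X'_i)\Big).
\]
Then $\partial f$ is the difference of the fingerprints of $X$ and $X'$. Moreover, $\E f=0$. Indeed, the first two terms have the same law, and the last two cancel in expectation, after summing over $i$, by \eqref{eq:balance}.

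The rows are independent, so $\E f_e^2$ is at most four times the expected number of paths that use $e$. For an endpoint $z$ of $e$, put
\[
V_z=\sum_vw(v)\,\pr_{y\sim\pi_{\theta v}}\big[z\text{ lies on }\pth_v(y)\big],
\]
where $v$ ranges over the $2n$ rows of $\lambda$ and $\mu$. All densities are at most $e^M$. Also $u\le6h(u)$ for $u\ge2$, so by \eqref{eq:cost} the expected number of paths with density above $2$ is at most $CL$. Hence
\begin{equation}\label{eq:fvar}
\E f_e^2\le C\min\{e^MV_z,\ V_z+L\}.
\end{equation}

\emph{Step 2: congestion.} Suppose that the path visits $z$ while it corrects coordinate $s$. Then $y_t=z_t$ for $t<s$, $z_t=o_t$ for $t>s$, and $z_s$ lies between $o_s$ and $y_s$. By log-concavity of the Poisson law, the last event has probability at most the ratio of the point probabilities of $z_s$ and $o_s$. So the path visits $z$ with probability at most
\[
r\,\pi_{\theta v}(z)/\pi_{\theta v}(o)\le C(1+|v|)^r\pi_{\theta v}(z).
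\]
Using $v_s\pi_v(z)=(z_s+1)\pi_v(z+e_s)$ and then \eqref{eq:ab}, we obtain
\begin{equation}\label{eq:V}
V_z\le C(1+|z|)^r\Big(\theta^{|z|}\sum_{l\in\N^r,\,|l|\le r}a_{z+l}+\theta^{|z|/2}L\Big).
\end{equation}

\emph{Step 3: the gain from thinning.} For $x\le z$ coordinatewise and $|l|\le r$,
\[
\nu_x=\sum_ya_y\Bin_{\theta^2}(y,x)\ge\eta^r\,a_{z+l}\,\Bin_{\theta^2}(z,x).
\]
By the binomial theorem,
\[
\frac{\theta^{|z|}\Bin_\theta(z,x)^2}{\Bin_{\theta^2}(z,x)}
=\binom zx\theta^{|x|}\Big(\frac{\theta\eta}{1+\theta}\Big)^{|z-x|}\le\Big(1-\frac\eta2\Big)^{|z|}.
\]
Together with \eqref{eq:V}, these give $V_z\Bin_\theta(z,x)^2\lesssim e^{-\eta|z|/3}(\nu_x+L)$. By \eqref{eq:fvar},
\begin{equation}\label{eq:gain}
\Bin_\theta(z,x)\,\E|f_e|\lesssim\omega(z)\sqrt{\nu_x+L},\qquad\text{where }\omega(z)=\min\{1,e^{M/2-\eta|z|/6}\}.
\end{equation}

\emph{Step 4: the coupling.} Decompose the net flow $f$ into paths and cycles, and discard the cycles. This matches the $n$ points of $X$ with the $n$ points of $X'$ by lattice paths, possibly of length zero, with at most $|f_e|$ paths on each edge $e$.

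For each matched pair, take $r$ independent infinite sequences of coins with heads probability $\theta$. Map $z\in\N^r$ to the point whose $s$th coordinate is the number of heads among the first $z_s$ coins of the $s$th sequence. Apply this map to the whole path. Given all earlier randomness, the points of $X$ are thinned independently, and so are those of $X'$. Adjacent points are sent to adjacent or equal points, so the images of the paths form a flow $g$ with $\partial g=G-G'$.

The image of an edge touches $x$ only if one of its endpoints is sent to $x$. By \eqref{eq:gain},
\[
\E\ell_x\le\sum_{z\ge x}\sum_{e\ni z}\Bin_\theta(z,x)\,\E|f_e|\lesssim\sqrt{\nu_x+L}\,\sum_{z\ge x}\omega(z).
\]
The left side of \eqref{eq:load} is therefore $\lesssim\sum_z(1+|z|)^{r+2}\omega(z)\lesssim1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lb}}\label{ss:finish}

For a nonnegative function $\Psi$ of fingerprints, a change of measure gives
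\begin{equation}\label{eq:change}
\E[\mathbf 1_{\Lambda\le A'}\Psi(G)\mid\cG]\le e^{A'}\,\E_{\theta^2\lambda}\Psi,\qquad
\E[\mathbf 1_{\Lambda'\le B'}\Psi(G')\mid\cG]\le e^{B'}\,\E_{\theta^2\zeta}\Psi .
\end{equation}
A subscript names the array from which an untilted sample is drawn.

\paragraph{The two samples overlap.}
Let $\cX=\{x:\nu_x\ge20L(1+|x|)\}$. By Fact~\ref{f:chernoff}, the fingerprint of a sample from $\theta^2\lambda$ is at least $\nu_x/4$ at every $x\in\cX$, except with probability $2e^{-5L}$. By \eqref{eq:change} and Claim~\ref{cl:ratio}, the same holds for $G$ with probability at least $0.98$. By Markov's inequality, the sum in \eqref{eq:load} is $\lesssim1$ with probability at least $0.99$.

On these events, every $x\in\cX$ has $\ell_x\lesssim\sqrt{\nu_x}$, and hence $2\ell_x\le G_x$. Moreover,
\[
\sum_{x\in\cX}\ell_x^2/G_x\lesssim1,\qquad\sum_{x\notin\cX}(1+|x|)\ell_x\lesssim\sqrt L .
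\]
By Lemma~\ref{lem:thin} and \eqref{eq:params}, the thinnings of $G$ and $G'$ then have affinity at least $e^{-\eta L}$.

Let $\mathcal E$ be the event that this affinity bound and the conclusions of Claims~\ref{cl:ratio} and~\ref{cl:close} all hold. It has probability at least $1/2$. Fix a value of $\cG$ with $\pr[\mathcal E\mid\cG]\ge1/2$. This fixes $\zeta$. By Claim~\ref{cl:close}, we have $\|\zeta\|\ge(1-C\gamma)k$, and $q'=\zeta/\|\zeta\|$ lies in $\orb q^{C\gamma}$.

Consider any test based on the fingerprint. Let $\Psi(G)$ be the probability that it rejects a thinning of $G$. On $\mathcal E$, Fact~\ref{f:aff} gives $\Psi(G)+1-\Psi(G')\ge e^{-2\eta L}/2$. So \eqref{eq:change} yields
\[
e^{A'}\pr_{\theta^3\lambda}[\text{reject}]+e^{B'}\pr_{\theta^3\zeta}[\text{accept}]\ge e^{-2\eta L}/4 .
\]
Both $A-A'$ and $B-B'$ are at least $\gamma^3L-C\gamma^4L$. Hence
\begin{equation}\label{eq:conf}
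e^{A}\pr_{\theta^3\lambda}[\text{reject}]+e^{B}\pr_{\theta^3\zeta}[\text{accept}]\ge5 .
\end{equation}

\paragraph{The bound on $S$.}
Let $m_1=\lfloor(1-\gamma)\theta^3\min(k,\|\zeta\|)\rfloor\ge(1-C\gamma)k$. A sample from either array in \eqref{eq:conf} has at least $m_1$ draws, except with probability $e^{-c\gamma^2k}\le e^{-L}/2$. Take any tester that uses $m_1$ samples and first relabels the rows at random. Running it on $m_1$ randomly chosen draws is a test based on the fingerprint. By \eqref{eq:conf},
\begin{equation}\label{eq:conf2}
e^A\pr_p[\text{reject}]+e^B\pr_{q'}[\text{accept}]\ge4 .
\end{equation}
A tester for $\orb p$ against $\orb{q'}$ with errors $e^{-A}$ and $e^{-B}$ would make the left side at most $2$. So $S>m_1$.

\paragraph{The bound on $K$.}
Let $k_1=(1-\gamma)m_1$, and let $P$ and $Q$ be the fingerprint laws of samples from $k_1p$ and $k_1q'$. Such a sample can be simulated from $m_1$ draws, except with probability $e^{-L}/2$. Apply \eqref{eq:conf2} to the test that rejects when $e^AP\le e^BQ$. It shows that $\min(e^AP,e^BQ)$ has total mass at least $1$. So there is a probability law $P^*$ with $P^*\le e^AP$ and $P^*\le e^BQ$.

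Reweight the sample from $k_1p$ by the density $P^*/P$. By Fact~\ref{f:marg}, the marginals form a tilt of cost at most $A$, and its mean is the mean $F^*$ of $P^*$. Thus $I(F^*\mid k_1p)\le A$. In the same way, $I(F^*\mid k_1q')\le B$. So $K\ge k_1$. \qed

\section{Proofs of the Main Theorems}\label{sec:proofs}

It suffices to prove each statement for small $\gamma$, with $C\gamma$ in place of $\gamma$ in the conclusion, and then to rescale $\gamma$. Put $A=\log(1/\alpha)$, $B=\log(1/\beta)$ and $L=A/\gamma$. Admissibility gives $A,B\in[\gamma^2L,L]$, and \eqref{eq:params} holds whenever $k\ge T/2$.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Run \textsc{UniversalTest}. By Lemma~\ref{lem:explain}, it accepts each $p\in\cP$ with probability at least $1-\alpha$. If the samples come from $q$, then with probability at least $1-\beta$ the distribution $q$ explains $F$ at level $B$. Suppose that this happens and the tester accepts. Then some $p\in\cP$ explains $F$ at level $A$. By Proposition~\ref{prop:lb}, both $K(\cP,\orb q^{C\gamma})$ and $S_2(\cP,\orb q^{C\gamma})$ are at least $(1-C\gamma)m$. This contradicts the assumed lower bound on $m$.
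\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:main}]
The first inequality of Theorem~\ref{thm:general} follows from Theorem~\ref{thm:universal}. For the second, take $k\ge T$ and $p,q,F$ as in Definition~\ref{def:K}. There are tilts of $kp$ and $kq$ with mean exactly $F$ and costs at most $A+\eta L$ and $B+\eta L$. By Lemma~\ref{lem:tilt}, $p$ and $q$ explain $F$ at levels $A$ and $B$. Proposition~\ref{prop:lb} gives $S_2(\cP,\cQ^{C\gamma})\ge(1-C\gamma)k$. Now take the supremum over $k$.

For Theorem~\ref{thm:main}, use $S_2\le S$ and the fact that moving a distribution by $\gamma$ changes its distance from $\cP$ by at most $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:est}]
Take $\alpha=\beta=\delta$, and form the set of distributions that explain $F$ at level $A$. By Lemma~\ref{lem:explain}, it contains the true distribution with probability at least $1-\delta$. Let $p$ and $q$ be two of its members. By Proposition~\ref{prop:lb}, some $q'\in\orb q^{C\gamma}$ has $S(\orb p,\orb{q'})>m_0$. Then $|f(p)-f(q')|\le2\eps$, since otherwise the estimator of $f$ would give a tester with $m_0$ samples. So the range of $f$ on the set has length at most $2\eps+C\gamma$.
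\end{proof}

\appendix

\section{Evaluating the Formula for Generalized Uniformity}\label{app:gu}

We prove Corollary~\ref{cor:gu}. Let $\ell=\log(1/\delta)$ and $k=(\kappa n^2\ell/\eps^4)^{1/3}$ for a fixed $\kappa\ne3$. Then $\ell=o(k)$ and $k=o(n)$. We show that, for small $\eps$, this $k$ is eventually feasible in Definition~\ref{def:K} if $\kappa<3$ and infeasible if $\kappa>3$. Thinning a tilt does not raise its cost, so feasibility is monotone in $k$. The corollary then follows from Theorem~\ref{thm:main}, with $\gamma$ a small multiple of $\xi\eps$.

Below, $p$ is uniform on $N$ elements, $t=k/N$, $\mu=kq$, $a=\Phi(kp)$ and $b=\Phi(kq)$.

\subsection{Feasibility for $\kappa<3$}

Let $\eps'=\eps+\eps^2$. Let $q$ take each of the values $(1\pm2\eps')/n$ exactly $\lfloor n/2\rfloor$ times, with any remaining entry equal to $1/n$. For large $n$ it is $\eps$-far from $\cP$. Take $N=\lfloor1/\|q\|_2^2\rfloor$. Then $t\to0$ and $kt^2=\Theta(\ell)$. Expanding the Poisson probabilities gives
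\[
|a_y-b_y|=O(\ell)\ \text{ for }y=1,2,\qquad a_3\sim kt^2/6,\qquad b_3/a_3\to1+4\eps^2+O(\eps^3).
\]
Set $F_1=a_1$, $F_2=a_2$, $F_3=(a_3+b_3)/2$, and $F_y=0$ for $y\ge4$. Tilt each row of $kp$ by multiplying its probability of $y\ge1$ by $F_y/a_y$ and putting the remainder at $0$. Do the same for $kq$ with $F_y/b_y$. The two tilts have the same mean.

In each cost, the values $y=1,2$ and $y\ge4$ contribute $O(t\ell)$, and $y=0$ contributes $O(nt^6)$. Both are $o(\ell)$. The value $y=3$ contributes
\[
(1+O(\eps))\,2\eps^4a_3=(1+O(\eps))\,\kappa\ell/3 .
\]
So both costs are eventually below $\ell$.

\subsection{Infeasibility for $\kappa>3$}

Suppose that $I(F\mid kp)\le\ell$ and $I(F\mid kq)\le\ell$ along a sequence, with $q$ $\eps$-far from $\cP$. By Lemma~\ref{lem:tilt},
\[
W(a,b)=o(k),\qquad |a_y-b_y|=O\big(\sqrt{\ell a_y}+\ell\big).
\]
Pass to a subsequence on which $t$ converges in $[0,\infty]$.

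\paragraph{Case 1: $t\to\infty$.}
Let $\varphi(u)=\min(u,|u-t|)$. Then $\sum_y\varphi(y)a_y\le N\sqrt t=o(k)$, so $\sum_i\E\varphi(\Poi(\mu_i))=o(k)$. For $u\le t/4$ we have $\E\varphi(\Poi(u))\ge u/2$. For $u>t/4$ we have $\E\varphi(\Poi(u))=\varphi(u)+o(u)$. So $\sum_i\varphi(\mu_i)=o(k)$, and $q$ is $o(1)$-close to $\cP$, a contradiction.

\medskip
In the remaining cases, draw $i\sim q$ and put $Z=\mu_i/t$. Writing $u(u-t)^2e^{-u}$ as a combination of Poisson probabilities gives
\begin{equation}\label{eq:v}
v:=\E\big[(Z-1)^2e^{-tZ}\big]=\frac{6(b_3-a_3)-4t(b_2-a_2)+t^2(b_1-a_1)}{kt^2}.
\end{equation}

\paragraph{Case 2: $t$ has a positive finite limit.}
Applying the bound on $W$ to the functions $(y-U)_+$, for large $U$, shows that $tZ$ is tight. By \eqref{eq:v}, $v\to0$. So $Z\to1$ in probability, and again $q$ is $o(1)$-close to $\cP$.

\paragraph{Case 3: $t\to0$.}
Applying the bound on $W$ to $(y-1)_+$ shows that $tZ\to0$ in probability. We claim that eventually $v\ge(4-O(\eps^{1/4}))\eps^2$. We may assume that $v\le4\eps^2$. After discarding mass $O(\eps^{3/2})+o(1)$, every remaining element has $\mu_i=o(1)$ and $|\mu_i/t-1|\le\eps^{1/4}$. By Cauchy--Schwarz, $q$ is within total variation distance
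\[
\tfrac12\big(1+O(\eps^{1/4})\big)\sqrt v+O(\eps^{3/2})+o(1)
\]
of the uniform distribution on these elements. This distance is at least $\eps$, which proves the claim.

Since $kt^2\ge k^3/n^2=\Omega(\ell)$, the terms of \eqref{eq:v} with $y=1,2$ are $o(1)$. So $b_3/a_3\ge1+(4-O(\eps^{1/4}))\eps^2$, and $a_3\ge(1-o(1))k^3/(6n^2)$. Since $h(1+x)=x^2/2+O(x^3)$, Lemma~\ref{lem:tilt} gives
\[
\ell\ge\max\big\{a_3h(F_3/a_3),\,b_3h(F_3/b_3)\big\}\ge\big(1-O(\eps^{1/4})\big)\,2\eps^4a_3\ge\big(1-O(\eps^{1/4})\big)\,\kappa\ell/3 .
\]
This is impossible for small $\eps$. \qed

\end{document}
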